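# The minimax risk of k-means, up to universal constants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how well $k$ centers can be learned from $n$ samples of an unknown distribution on the unit ball of $\mathbb R^d$. For all $n\ge1$, $k\ge2$ and $1\le d\le\infty$, the minimax excess distortion is within universal constant factors of
$$k^{-2/d}\min\Big\{1,\sqrt{k\min\{d,\log k\}/n}\Big\}.$$
This closes the gap left by Bartlett, Linder and Lugosi in 1998. In fixed dimension their lower bound is the truth. In Hilbert space it is not: the rate is $\sqrt{k\log k/n}$ rather than $\sqrt{k/n}$.

## 1. Introduction

Let $\mathbb B$ be the closed unit ball of $\mathbb R^d$, or of $\ell_2$ when $d=\infty$. For a finite set of centers $C$ and a probability measure $\nu$, write
$$\delta_C(x)=\min_{c\in C}\|x-c\|,\qquad D_\nu(C)=\int\delta_C^2\,d\nu,\qquad D_k^*(\nu)=\inf_{|C|\le k}D_\nu(C).$$
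A rule receives $n$ independent samples from an unknown $\mu$ on $\mathbb B$ and outputs a set $\hat C$ of at most $k$ centers. The *minimax excess distortion* is
$$J(n,k,d)=\inf_{\hat C}\ \sup_\mu\ \big(\mathbb E D_\mu(\hat C)-D_k^*(\mu)\big).$$
Throughout, $\lesssim$, $\gtrsim$, $\asymp$ and $O(\cdot)$ hide universal constants.

### Previous results

Bartlett, Linder and Lugosi [4] proved, for $k\ge3$ and $n$ large enough, that
$$\sqrt{\frac{k^{1-4/d}}{n}}\ \lesssim\ J(n,k,d)\ \lesssim\ \sqrt{\frac{d\,k^{1-2/d}\log n}{n}}.$$
The true dependence on $k$ and $d$ was left open. Antos [1] simplified the lower bound and treated $k=2$. The bound $J\lesssim\sqrt{kd/n}$ is also known [4, 17].

Dimension-free upper bounds began with $k/\sqrt n$, due to Biau, Devroye and Lugosi [5]. Fefferman, Mitter and Narayanan [9] obtained $\sqrt{k/n}$ up to logarithms of $k$ and $n$; see also [6, 10, 16]. The best such bound we know is $16\log(n/k)\sqrt{k\log k/n}$, due to Appert and Catoni [2]. To our knowledge, the order of the lower bound has not been improved since [4].

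### The result

**Theorem 1.** Let $n\ge1$, $k\ge2$, $d\in\{1,2,\dots,\infty\}$ and $\Lambda=\min\{d,\log_2k\}$. Then
$$J(n,k,d)\ \asymp\ k^{-2/d}\min\Big\{1,\sqrt{k\Lambda/n}\Big\}.$$
If $d\ge3$ and $n\ge k\Lambda$, every minimizer of the empirical distortion attains this rate.

The theorem improves on previous work in three ways.

1. **Low dimension.** The upper bound of [4] improves by a factor $k^{1/d}\sqrt{\log n}$. For example, the rate for scalar quantization is $k^{-3/2}n^{-1/2}$.
2. **High dimension.** The factor $\log(n/k)$ in [2] is removed.
3. **Lower bound.** The bound of [4] improves by a factor $\sqrt\Lambda$, for every $n\ge k\Lambda$. In particular, the sample complexity of $k$-means in Hilbert space, to small additive error $\varepsilon$, is $\Theta(k\log k/\varepsilon^2)$.

We do not optimize constants, and the one in the lower bound is extremely small.

### Ideas and credit

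Our starting point is the coreset analysis of Cohen-Addad, Larsen, Saulpic, Schwiegelshohn and Sheikh-Omar [7]. They fix a reference solution $\mathcal A$ and subtract from each point's cost a term that depends only on its reference cluster. They then chain the remainder at the scale $\sqrt{\mathrm{cost}(p,C)\,\mathrm{cost}(p,\mathcal A)}$ instead of $\mathrm{cost}(p,C)$.

Section 3 applies this idea with $\mathcal A$ a $k$-point net of the ball. The variance of the remainder is then $k^{-2/d}$ times the distortion, which produces the exponent $4/d$. We control the subtracted term by local optimality, in the spirit of the distortion mismatch estimates of [14].

Section 2 uses transport duality to balance the cells, and then Gaussian comparison in place of chaining.

For the lower bound we build a source with very many exactly optimal clusterings, and certify their optimality with the facility location dual [15]. The construction draws on:

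- codes with exponentially many minimum-weight words [3];
- locally dense codes [8];
- the Rödl nibble [18];
- a function field analogue of the point–line configurations of Goh and Hatami [13].

**Notation.** The sample is $X_1,\dots,X_n$, with empirical measure $\mu_n$. An independent copy is $X_1',\dots,X_n'$, with empirical measure $\mu_n'$. The multiset of all $2n$ points is $Z$. We write $\nu f=\int f\,d\nu$, and we use the elementary inequality $\mathbb E D_k^*(\mu_n)\le D_k^*(\mu)$.

Given an empirical minimizer, assign each sample point to a nearest center and discard the unused centers. This can only increase $D_\mu$. By optimality each remaining center is the mean of its cluster, so it lies in $\mathbb B$. We always assume this has been done.

## 2. The dimension-free upper bound

**Proposition 2.** If $n\ge k$, every empirical minimizer $\hat C$ satisfies $\mathbb E D_\mu(\hat C)-D_k^*(\mu)\lesssim\sqrt{k\log k/n}$.

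*Proof.* The left side is at most $\mathbb E[D_{\mu_n'}(\hat C)-D_{\mu_n}(\hat C)]$.

**Step 1: a balanced class.** Put $s=\lceil n/k\rceil$. For $\theta=(n_j,c_j,b_j)_{j\le2k}$ let
$$f_\theta(x)=\min_j\big(\|x-c_j\|^2+b_j\big).$$
Let $\Theta(Z)$ be the set of $\theta$ with the following two properties.

- For each $j$, we have $n_j\in\{0,\dots,s\}$ and $b_j\in[0,4]$, and $c_j$ is the mean of a nonempty submultiset of $Z$ with at least $n_j$ members.
- $Z$ can be split into parts of sizes $2n_j$ so that, on part $j$, the minimum defining $f_\theta$ is attained by $j$.

We claim that some $\theta\in\Theta(Z)$ satisfies
$$D_{\mu_n'}(\hat C)-D_{\mu_n}(\hat C)\le(\mu_n'-\mu_n)f_\theta. \tag{1}$$

Cut the clusters of $\hat C$ into at most $2k$ nonempty pieces of sizes $n_j\le s$. Let $c_j$ be the center of the cluster containing piece $j$. Take a minimum-cost assignment of $Z$ to the pieces, with cost $\|x-c_j\|^2$, in which piece $j$ receives exactly $2n_j$ points.

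Duality for the transportation problem gives numbers $b_j$ such that every point is assigned to an index minimizing $\|x-c_j\|^2+b_j$. Every piece receives a point, so $b_j-b_{j'}\le4$ for all $j,j'$. After a common shift, $b_j\in[0,4]$. For unused indices, set $n_j=0$ and $(c_j,b_j)=(c_1,b_1)$. Then
$$\sum_if_\theta(X_i)\le nD_{\mu_n}(\hat C)+\sum_jn_jb_j,$$
$$\sum_{x\in Z}f_\theta(x)\ge nD_{\mu_n}(\hat C)+nD_{\mu_n'}(\hat C)+2\sum_jn_jb_j .$$
Subtracting twice the first inequality from the second gives (1).

**Step 2: Gaussian comparison.** The class $\Theta(Z)$ is unchanged when $X_i$ and $X_i'$ are swapped. By symmetrization, the expectation of the right side of (1) is therefore at most a constant times
$$\frac1n\,\mathbb E\sup_{\theta\in\Theta(Z)}\sum_i\gamma_i\big(f_\theta(X_i')-f_\theta(X_i)\big), \tag{2}$$
where the $\gamma_i$ are independent standard Gaussians. Condition on the samples and work in their linear span.

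For $\theta,\theta'\in\Theta(Z)$ let $e_j=4\|c_j-c_j'\|+|b_j-b_j'|$. If $x$ lies in part $j$ for $\theta$ and in part $j'$ for $\theta'$, then $|f_\theta(x)-f_{\theta'}(x)|\le\max\{e_j,e_{j'}\}$. With $y_j=\sqrt{n_j}\,(c_j,b_j,1)$, this gives
$$\sum_{x\in Z}(f_\theta(x)-f_{\theta'}(x))^2\le2\sum_j(n_j+n_j')e_j^2\lesssim\sum_j\|y_j-y_j'\|^2 .$$
The last step uses the identity
$$\sqrt{n_j}(c_j-c_j')=\Big(\sqrt{n_j}c_j-\sqrt{n_j'}c_j'\Big)+\Big(\sqrt{n_j'}-\sqrt{n_j}\Big)c_j',$$
the same identity for $b_j$, and both with $\theta,\theta'$ exchanged.

By the Sudakov–Fernique inequality, (2) is at most a constant times
$$\frac1n\sum_{j\le2k}\Big(\sqrt s+\mathbb E\sup_\theta\sqrt{n_j}\,|\langle G,c_j\rangle|\Big),$$
where $G$ is a standard Gaussian vector.

**Step 3: means of large subsets have small width.** Let $Y=\frac1{2n}\sum_{x\in Z}e^{\langle G,x\rangle^2/4}$. Then $Y\ge1$ and $\mathbb EY\le\sqrt2$. If $n_j\ge1$, Jensen's inequality gives $e^{\langle G,c_j\rangle^2/4}\le2nY/n_j$. Since $u\mapsto u\ln(ea/u)$ increases on $(0,a]$,
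$$n_j\langle G,c_j\rangle^2\le4s\ln(2enY/s)\le4s\ln(2ekY).$$
The right side has expectation at most $4s\ln(8k)$. Hence (2) is $\lesssim k\sqrt{s\log k}/n\lesssim\sqrt{k\log k/n}$. ∎

## 3. The upper bound in finite dimension

In this section $d<\infty$ and $n\ge kd$. Put
$$\Delta=4k^{-1/d},\qquad\varepsilon=\sqrt{kd/n}\le1,\qquad\tau=64\Delta^2/k .$$
Let $0<r\le4$. By comparing volumes, a subset of $\mathbb B$ with pairwise distances greater than $r$ has at most $(4/r)^d=k(\Delta/r)^d$ points. So $\mathbb B$ contains an $r$-net of at most that size.

**The rule.** Let $k_0=0$ if $d\ge3$, and $k_0=\lfloor\varepsilon k/2\rfloor$ if $d\le2$. The set $\hat C$ consists of an empirical minimizer with $k-k_0$ centers and, if $k_0\ge1$, a $4k_0^{-1/d}$-net with at most $k_0$ points.

**Proposition 3.** This rule satisfies $\mathbb E D_\mu(\hat C)-D_k^*(\mu)\lesssim\varepsilon\Delta^2$.

### 3.1 Local optimality

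**Lemma 4.** For finitely supported $\nu$ on $\mathbb B$ and $j\ge2$, we have $D_{j-1}^*(\nu)-D_j^*(\nu)\le128\,j^{-1-2/d}$.

*Proof.* Take an optimal solution with $j$ centers. We may assume that all $j$ clusters are nonempty, since otherwise the difference is zero. More than $j/2$ clusters have mass at most $2/j$. Two of their centers are within distance $4(2/j)^{1/d}\le8j^{-1/d}$. Reassign one of these two clusters to the other's center. Its old center was its mean, so the cost rises by at most $(2/j)\cdot64j^{-2/d}$. ∎

The rule has three properties.

- **(P1)** $D_{\mu_n}(\hat C)\le D_k^*(\mu_n)+O(\varepsilon\Delta^2)$. In particular $D_{\mu_n}(\hat C)\lesssim\Delta^2$.
- **(P2)** For every point $a$, $\ \mu_n\big[(\delta_{\hat C}^2-\|\cdot-a\|^2)_+\big]\le\tau$.
- **(P3)** $\delta_{\hat C}\le R$ on $\mathbb B$, where $R=2$ if $d\ge3$, and $R=\min\{2,4\Delta/\varepsilon\}$ if $d\le2$.

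For (P1), apply Lemma 4 $k_0$ times and note that $D_k^*\le\Delta^2$.

The left side of (P2) is the gain from adding the center $a$. For the empirical minimizer alone, Lemma 4 bounds this gain by $128(k/2)^{-1-2/d}\le\tau$. Adding the net only reduces it.

For (P3) with $d\le2$, either $k_0\ge\varepsilon k/4$ and the net gives the bound, or $k_0=0$ and $4\Delta/\varepsilon>2$.

By (P1), it suffices to show that
$$\mathcal E:=\mathbb E\big[(\mu-\mu_n)\delta_{\hat C}^2\big]\lesssim\varepsilon\Delta^2 .$$

### 3.2 The case $d\ge2$

Let $r_j=2^j\Delta$, and let $T$ be the least $j\ge0$ with $2r_j\ge R$. For $j\le T$ fix an $r_j$-net $A_j\subset\mathbb B$ with $|A_j|\le k2^{-jd}$. Let $a_0(x)$ be a point of $A_0$ nearest to $x$, and let $a_{j+1}(x)$ be a point of $A_{j+1}$ nearest to $a_j(x)$. Ties are broken in a fixed order. Then $\|x-a_j(x)\|\le2r_j$. Define
$$u_{j,C}(x)=\big(\delta_C(a_j(x))-4r_j\big)_+ .$$
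The triangle inequality gives
$$0\le u_{j,C}-u_{j+1,C}\le6r_j,\qquad u_{j,C}\le(\delta_C-2r_j)_+,\qquad\delta_C\le u_{0,C}+5\Delta. \tag{3}$$
Write $\delta_C^2=\psi_C+u_{0,C}^2$. The second term depends only on $a_0(x)$. The first obeys a geometric-mean bound as in [7]:
$$0\le\psi_C\le10\,\Delta\,\delta_C .$$

**The term $\psi_C$.** Let $\|\cdot\|_Z$ be the $L_2$ norm of the uniform measure on $Z$, and let $w_C=\Delta+\|\delta_C\|_Z$. Consider the functions $\psi_C/w_C$, for $C\subset\mathbb B$ with $|C|\le k$. Each has norm at most $10\Delta$.

Suppose $C$ and $C'$ are at Hausdorff distance $h\le\Delta$. Then $|\psi_C-\psi_{C'}|\le2h(\delta_C+\delta_{C'})$ and $|w_C-w_{C'}|\le h$, so
$$\|\psi_C/w_C-\psi_{C'}/w_{C'}\|_Z\le14h .$$
For $\alpha\le1$, an $\alpha\Delta$-net with at most $k\alpha^{-d}$ points has at most $(e\alpha^{-d})^k$ subsets of size at most $k$. This bounds the covering number of our class at radius $14\alpha\Delta$.

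Let $\xi=\sup_C|(\mu_n'-\mu_n)\psi_C|/w_C$. The class depends only on $Z$, so inserting random signs does not change the law of $\xi$. Dudley's inequality, in its tail form [21, Theorem 8.1.6], then gives
$$(\mathbb E\xi^2)^{1/2}\lesssim\frac\Delta{\sqrt n}\int_0^1\sqrt{k+kd\ln(1/\alpha)}\,d\alpha\lesssim\varepsilon\Delta .$$
By (P1), $\mathbb Ew_{\hat C}^2\lesssim\Delta^2+\mathcal E_+$. By Cauchy–Schwarz,
$$\mathbb E(\mu-\mu_n)\psi_{\hat C}\le\mathbb E[\xi w_{\hat C}]\lesssim\varepsilon\Delta\big(\Delta+\sqrt{\mathcal E_+}\big). \tag{4}$$

**The term $u_{0,C}^2$.** Write $u_j=u_{j,\hat C}$, $U_j=\|u_j\|_{L_2(\mu)}$ and $V_j=\|u_j\|_{L_2(\mu_n)}$. By (3), both sequences are nonincreasing. By (3) and (P3), $u_T=0$. Also by (3),
$$u_j(x)^2\le\big(\delta_{\hat C}(x)^2-\|x-a_j(x)\|^2\big)_+ .$$
Summing (P2) over $a\in A_j$ therefore gives $V_j^2\le|A_j|\tau$.

Let
$$h_j^2=\sum_{a\in A_j}\Big(\sqrt{\mu\{a_j=a\}}-\sqrt{\mu_n\{a_j=a\}}\Big)^2 .$$
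Since $(\sqrt p-\sqrt{p'})^2\le(p-p')^2/p$, we have $\mathbb Eh_j^2\le|A_j|/n$.

The function $u_j^2-u_{j+1}^2$ depends only on $a_j(x)$ and lies between $0$ and $12r_ju_j$. Put $\beta_j=12r_jh_j$. Factoring $p-p'=(\sqrt p-\sqrt{p'})(\sqrt p+\sqrt{p'})$ and applying Cauchy–Schwarz gives
$$(\mu-\mu_n)(u_j^2-u_{j+1}^2)\le\beta_j(U_j+V_j). \tag{5}$$
Let $S=\sum_{j<T}\beta_j$. Summing (5) from $j$ onwards gives $U_j^2-V_j^2\le S(U_j+V_j)$, so $U_j\le V_j+S$. Substituting this back into (5) and summing,
$$(\mu-\mu_n)u_0^2\le2\sum_{j<T}\beta_jV_j+S^2 .$$
Taking expectations,
$$\mathbb E(\mu-\mu_n)u_0^2\lesssim\varepsilon\Delta^2\sum_{j<T}2^{j(1-d)}+\varepsilon^2\Delta^2\Big(\sum_{j<T}2^{j(1-d/2)}\Big)^2\lesssim\varepsilon\Delta^2. \tag{6}$$
Indeed, the first sum is at most $2$. The second is $O(1)$ if $d\ge3$, and equals $T\le\log_2(4/\varepsilon)$ if $d=2$.

Adding (4) and (6) gives $\mathcal E\lesssim\varepsilon\Delta^2+\varepsilon\Delta\sqrt{\mathcal E_+}$. Hence $\mathcal E\lesssim\varepsilon\Delta^2$.

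### 3.3 The case $d=1$

Partition $[-1,1]$ into its maximal dyadic subintervals $Q$ satisfying $\mu(Q)|Q|^2\le\tau$. This partition is finite and deterministic. Let $Q'$ denote the parent of $Q$, so that $\mu(Q')|Q'|^2>\tau$. Call $Q$ *good* if $Q=[-1,1]$ or $\mu_n(Q')\ge\mu(Q')/2$.

On a good interval, $\delta_{\hat C}\le6|Q|$. This is clear for $Q=[-1,1]$. Otherwise, a center added at a point violating the bound would gain at least $3|Q'|^2\mu_n(Q')>\tau$, contradicting (P2).

So on a good interval, $f=\delta_{\hat C}^2$ is at most $36|Q|^2$ and is $12|Q|$-Lipschitz. Integration by parts gives
$$(\mu-\mu_n)(f1_Q)\le36|Q|^2\,|(\mu-\mu_n)(Q)|+12|Q|\int_Q|(\mu-\mu_n)(Q\cap(t,\infty))|\,dt .$$
The right side has expectation at most $48|Q|^2\sqrt{\mu(Q)/n}\le48|Q|\sqrt{\tau/n}$.

Now let $v=n\mu(Q')\ge n\tau/(4|Q|^2)$. By Chernoff's bound, $Q$ is bad with probability at most $e^{-v/8}$. In that case it contributes at most $R^2\mu(Q')\le\tau v$, because $R^2\le n\tau$. The expected contribution of this event is at most
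$$\tau ve^{-v/8}\lesssim\tau/\sqrt v\le2|Q|\sqrt{\tau/n}.$$

Since $\sum|Q|=2$, we get $\mathcal E\lesssim\sqrt{\tau/n}=2\varepsilon\Delta^2$. This proves Proposition 3. ∎

**Remark.** For $d=1$, plain empirical minimization is not optimal. Put mass $1/n$ at $1$ and spread the rest uniformly on $[-1,0]$. With probability at least $1/4$ the atom is not sampled, and the excess distortion is then at least $1/n-O(k^{-3})$. This is much larger than $k^{-3/2}n^{-1/2}$ when $k\le n\ll k^3$.

## 4. Lower bounds from tied optima

**Definition.** Let $\Gamma\ge1$. A *$\Gamma$-gadget with parameters $(N,K)$* is a finite family of points $p$ of norm at most $\Gamma$, together with weights $w_p>0$, prices $\alpha_p\in(0,2]$ and a number $\lambda>0$. Among the points, $N$ are designated *light* and have weight $1$. The total weight is at most $\Gamma N$. We require:

- **(G1)** For every point $c$ of the space, $\sum_pw_p(\alpha_p-\|p-c\|^2)_+\le\lambda$.
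- **(G2)** For each sign vector $\sigma$ on the light points there is a map $\pi_\sigma$, taking at most $K$ values, with
$$\sum_pw_p\|p-\pi_\sigma(p)\|^2=\sum_pw_p\alpha_p-\lambda K .$$
Moreover, for uniformly random $\sigma$,
$$\mathbb E_\sigma\sum_{p\text{ light}}\sigma_p\|p-\pi_\sigma(p)\|^2\le-N/\Gamma .$$

Condition (G1) certifies that every $\pi_\sigma$ is an optimal $K$-clustering. Condition (G2) says that the optima are varied enough to correlate with random signs. Both conditions persist in any larger ambient space.

**Lemma 5.** Suppose a $\Gamma$-gadget exists in dimension at most $d$, with $K\le k$. Then, for some $c_\Gamma>0$ depending only on $\Gamma$,
$$J(n,k,d)\ge c_\Gamma\,k^{-2/d}\min\Big\{1,\sqrt{kN/(Kn)}\Big\}.$$

*Proof.* Take $L=\lfloor k/K\rfloor$ copies of the gadget. Add $k-LK$ single points, each of weight $\lambda$ and price $1$. Translate these at most $k$ objects to sites at mutual distance at least $2\Gamma+4$.

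The result fits in a ball of radius $O(\Gamma k^{1/d})$, by a volume argument, or by using orthogonal sites if $d=\infty$. Rescaling into $\mathbb B$ accounts for the factor $k^{-2/d}$, so we work unscaled.

No point $c$ is within distance $\sqrt2$ of two objects, so (G1) holds for the union. Let $N'=LN\ge kN/(2K)$, and let $V=\sum_pw_p\alpha_p-\lambda k$, with the sum taken over the union. Put
$$\eta=\tfrac1{12\Gamma}\min\{1,\sqrt{N'/n}\}.$$
Draw $\sigma\in\{\pm1\}^{N'}$ uniformly, and change the weight of each light point to $1+\eta\sigma_p$. Let $Z_\sigma$ be the total weight and $\mu_\sigma$ the normalized measure. In one gadget, (G2) implies $\lambda K\le\sum w_p\alpha_p\le2\Gamma N$. Hence $N'/2\le Z_\sigma\le4\Gamma N'$.

Use the maps of (G2) in each copy, and one center for each single point. This gives
$$\mathbb E\big[Z_\sigma D_k^*(\mu_\sigma)\big]\le V-\eta N'/\Gamma. \tag{7}$$

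Now consider any rule $\hat C$. Let
$$v_p=\min\{\alpha_p,\delta_{\hat C}(p)^2\}\ \ge\ \alpha_p-\sum_{c\in\hat C}(\alpha_p-\|p-c\|^2)_+ .$$
By (G1), $\sum w_pv_p\ge V$. Therefore
$$Z_\sigma D_{\mu_\sigma}(\hat C)\ge V+\eta\sum_{p\text{ light}}\sigma_pv_p. \tag{8}$$

Let $\sigma$ and $\sigma'$ differ in one sign. The two vectors of square roots of the weights differ by at most $2\eta$ in norm. After normalization,
$$\|\sqrt{\mu_\sigma}-\sqrt{\mu_{\sigma'}}\|_2\le4\eta/\sqrt{N'/2}.$$
The total variation distance between the laws of the two samples is at most $\sqrt n$ times this, hence at most $1/(2\Gamma)$. Since $v_p\in[0,2]$, it follows that $\mathbb E[\sigma_pv_p]\ge-1/(2\Gamma)$.

Combining this with (7) and (8),
$$\mathbb E\big[Z_\sigma\big(D_{\mu_\sigma}(\hat C)-D_k^*(\mu_\sigma)\big)\big]\ge\eta N'/(2\Gamma).$$
The excess distortion is nonnegative and $Z_\sigma\le4\Gamma N'$. So its mean is at least $\eta/(8\Gamma^2)$. ∎

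To check (G1) we use the following fact. If a set of points has pairwise squared distances at least $2\rho$, then for every $c$,
$$\sum_p(\rho-\|p-c\|^2)_+\le\rho. \tag{9}$$
Indeed, any $j\ge1$ of the points satisfy $\sum_p\|p-c\|^2\ge\frac1{2j}\sum_{p,p'}\|p-p'\|^2\ge(j-1)\rho$.

**The three-point gadget.** Take light points $0,1,2\in\mathbb R$, with $K=2$ and $\alpha_p=\lambda=1/2$. Then (9) gives (G1). The clusterings $\{0,1\},\{2\}$ and $\{0\},\{1,2\}$ both cost $1/2$. Choosing the better one for $\sigma$ gives expected signed cost
$$\tfrac14\mathbb E[\sigma_1+\min\{\sigma_0,\sigma_2\}]=-\tfrac18 .$$
So this is a $24$-gadget in dimension one. With Lemma 5 it recovers the lower bound of [4].

## 5. A gadget with logarithmically many light points per center

**Proposition 6.** There are universal constants $\Gamma$ and $C_1$ such that, for every sufficiently large power $g$ of $2^{50}$, there is a $\Gamma$-gadget in dimension at most $C_1g$ with $\log_2K\le C_1g$ and $N/K\ge g/C_1$.

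Here is the plan. Every light point has a default cluster, built around a heavy *anchor*, in which its cost is about $\rho$. It also lies on many *lines*, which are clusters in which its cost is smaller by a constant. The parameters are tuned so that all families of a given number of disjoint lines yield exactly optimal clusterings. Given random signs, we choose lines that contain only positive points.

### 5.1 Disjoint edges in a random vertex set

A hypergraph is *linear* if any two edges share at most one vertex.

**Lemma 7.** Consider a sequence of linear, $r$-uniform, $M$-regular hypergraphs on $N$ vertices, with $r\to\infty$, $r\le0.01\ln M$ and $\ln N=O(\ln M)$. Keep each vertex independently with probability $1/2$. With probability $1-o(1)$, the kept set contains disjoint edges covering at least $N/40$ vertices.

*Proof.* For $0\le j\le r$ put $D_j=2^{1-r}e^{-j}M$ and $\xi_j=5^jM^{-1/4}$. Then $D_j\ge M^{0.98}$ and $\xi_j\le M^{-1/5}$. Call a vertex set *$j$-regular* if all degrees in the hypergraph it induces lie in $(1\pm\xi_j)D_j$.

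By linearity, the degree of a kept vertex is binomial with mean $D_0$. By Chernoff's bound and a union bound, with probability $1-o(1)$ the kept set $V_0$ is $0$-regular and $|V_0|\ge0.4N$. Fix such a set.

Suppose $V_j$ is $j$-regular and $|V_j|\ge0.3N$. Select each edge inside $V_j$ independently with probability $\gamma=1/((r-1)D_j)$. Obtain $V_{j+1}$ by deleting all vertices of selected edges.

*Degrees.* Fix $v\in V_j$. For each edge $e\ni v$ inside $V_j$, let $Y_e$ indicate that no selected edge avoiding $v$ meets $e$. If $v$ survives, its new degree is $\sum_eY_e$.

By linearity, $Y_e$ depends on exactly $\sum_{u\in e\setminus v}(\deg u-1)$ selections. Hence $\mathbb EY_e=(1\pm2\xi_j)e^{-1}$, and $\mathbb E\sum_eY_e=(1\pm4\xi_j)D_{j+1}$. Also by linearity, each selection influences at most $r$ of the $Y_e$.

The read-$r$ Hoeffding inequality [12] says that a sum of $D$ indicators with this property deviates from its mean by at least $u$ with probability at most $2e^{-2u^2/(rD)}$. Apply it with $u=\xi_jD_{j+1}$ and take a union bound over $v$. It shows that $V_{j+1}$ is $(j+1)$-regular with probability $1-o(1)$.

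*Progress.* Let $X$ be the number of selected edges, and $X'$ the number of those meeting no other selected edge. Then
$$\mathbb EX=(1+o(1))|V_j|/r^2,\qquad\mathbb EX'=(e^{-1}+o(1))\,\mathbb EX .$$
Changing one selection changes $X'$ by at most $r$. The Efron–Stein inequality therefore gives $\operatorname{Var}X'\le r^2\,\mathbb EX$. Also $\operatorname{Var}X\le\mathbb EX$, and $\mathbb EX/r^2\to\infty$ because $N\ge M$. By Chebyshev's inequality, with probability $1-o(1)$ we have $X\ge|V_j|/(2r^2)$ and $X'\ge X/4$.

Fix an outcome with all these properties, and add the $X'$ isolated edges to our family. They cover at least a quarter of the vertices deleted in this round. They also cover at least $0.3N/(8r)$ vertices.

Stop once $0.1N$ vertices have been deleted in total, or after $r$ rounds. In either case the family covers at least $N/40$ vertices. ∎

### 5.2 The algebraic ingredients

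We use the following standard facts about function fields [19]: the Riemann–Roch theorem, weak approximation, and the bound $(1+\sqrt q)^{2\,\mathrm{genus}}$ on the number of divisor classes of a given degree. As usual, $L(G)$ is the Riemann–Roch space of a divisor $G$.

Let $q=2^{100}$, and let $g$ be a large power of $2^{50}$. The Garcia–Stichtenoth tower [11] contains a function field over $\mathbb F_q$ with genus at most $g$ and at least $(2^{50}-1)g$ rational places.

Put $m=100g$. Fix a set $\mathcal P$ of $2^{25}m$ rational places and one further rational place $P_\infty$. The *support* of a function $f$ with no poles in $\mathcal P$ is $\{P\in\mathcal P:f(P)\ne0\}$. Its *weight* is the size of its support.

**Many functions of minimum weight.** The set $\mathcal P$ has at least $2^{25m}=q^{25g}$ subsets $S$ of size $m$. There are at most $q^{2g}$ divisor classes of each degree. So at least $q^{23g}$ of the divisors $D_S=\sum_{P\in\mathcal P\setminus S}P$ lie in a single class.

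Choose a divisor $G$ in that class that involves no place of $\mathcal P$. For each such $S$, choose a function with divisor $D_S-G$. It lies in $L(G)$ and has support exactly $S$. Since $\deg G=|\mathcal P|-m$, for every $e\ge0$,
$$\text{each nonzero element of }L(G-eP_\infty)\text{ has weight at least }m+e. \tag{10}$$

The subspace $L(G-20gP_\infty)$ has codimension at most $20g$ in $L(G)$. So at least $q^{3g}$ of our functions lie in one coset of it. Fix one of these, $f_0$, with support $S_0$. Since $S_0$ has $2^m=q^g$ subsets, we can find a set $A$ of $M=q^g$ other functions in this coset whose supports all have the same intersection with $S_0$.

Let $f\in A$ have support $S$. Applying (10) to $f-f_0$ gives $|S_0\cup S|\ge m+20g$, so $|S_0\setminus S|\ge20g$. Hence there is a set $U\subset S_0$ of size $10g$ on which every $f\in A$ vanishes.

Define
$$\mathcal Y=L(G-17gP_\infty),\qquad\mathcal X=L(3gP_\infty).$$
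These spaces have the following properties.

- **(A1)** Nonzero elements of $\mathcal Y$ have weight at least $1.17m$. Elements of $sf_0+\mathcal Y$, for $s\in\mathbb F_q\setminus\{0\}$, have weight at least $m$.
- **(A2)** $\mathcal X$ contains the constants, and $x(f-f_0)\in\mathcal Y$ for all $x\in\mathcal X$ and $f\in A$.
- **(A3)** A uniformly random $x\in\mathcal X$ takes independent uniform values at any $g$ places of $\mathcal P$.

Property (A1) follows from (10), which also shows that $f_0\notin\mathcal Y$. Property (A2) is immediate from the definitions. Property (A3) follows from Riemann–Roch, since $3g-g>2g-2$.

**Nearly orthogonal multipliers.** Let $I$ be the list of the places of $\mathcal P$, with those of $U$ listed twice. Let $I_0$ be the sublist of the $110g$ entries that lie in $S_0$. Put
$$\rho=1.17,\qquad\kappa=1-1/q,\qquad t=\lfloor c_1g\rfloor,$$
where $c_1\le1/(2q)$ is a small universal constant.

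**Lemma 8.** There are $x_1,\dots,x_t\in\mathcal X$ such that the $qt$ functions $x_i+s$, for $i\le t$ and $s\in\mathbb F_q$, are distinct, and the matrix
$$H_{ii'}=\frac1m\sum_{P\in I_0}\Big(1[x_i(P)=x_{i'}(P)]-\frac1q\Big)$$
has operator norm at most $\rho$.

*Proof.* Choose the $x_i$ independently and uniformly. Split $I_0$ into $110$ blocks, each consisting of $g$ distinct places. For a block and a nontrivial additive character $\chi$ of $\mathbb F_q$, form the $g\times t$ matrix $B=(\chi(x_i(P)))_{P,i}$. Since $q$ is even, (A3) shows that its entries are independent uniform signs.

Such a matrix satisfies $\|B\|\le\sqrt g+C\sqrt t+u$ with probability at least $1-2e^{-cu^2}$, for universal $C,c>0$ [20, Theorem 5.39]. So, for small $c_1$ and large $g$, we can choose the $x_i$ so that all $110(q-1)$ matrices satisfy $\|B\|^2\le1.05g$.

Orthogonality of characters gives $H=\frac1{qm}\sum B^{\mathsf T}B$, summed over all these matrices. Hence $\|H\|\le1.155$.

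Finally, suppose $x_i-x_{i'}$ were constant for some $i\ne i'$. Two columns of $B$ would then agree up to sign, forcing $\|B\|^2\ge2g$. ∎

Note that $H_{ii}=1.1\kappa$. By Lemma 8 there are vectors $z_1,\dots,z_t\in\mathbb R^t$ with
$$\kappa\langle z_i,z_{i'}\rangle=\rho\,1[i=i']-H_{ii'} .$$
They all have squared norm $\zeta=\rho/\kappa-1.1$. Define $\beta>0$ by
$$1+\zeta+\beta^2=\rho .$$
Then $\beta^2=0.1-\rho/(q-1)>0.09$.

### 5.3 The points

For $s\in\mathbb F_q$ let $\omega_s=e_s-\frac1q\mathbf 1\in\mathbb R^q$. Then $\langle\omega_s,\omega_{s'}\rangle=1[s=s']-1/q$. In particular $\|\omega_s\|^2=\kappa$, and $\|\omega_s-\omega_{s'}\|^2=2$ for $s\ne s'$.

For a function $v$, let $\phi(v)=m^{-1/2}(\omega_{v(P)})_{P\in I}$. Let $\phi_S(v)$ be the same vector with the blocks indexed by places of $S$ replaced by zero. Put
$$W=640q,\qquad\theta=\rho/(Wt),\qquad\lambda=\rho t .$$
For $i\le t$, $s\in\mathbb F_q$ and $y\in\mathcal Y$, define
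$$p(i,s,y)=\big(\phi(y+(x_i+s)f_0),\ \omega_s\otimes z_i,\ \beta\omega_s,\ 0\big),$$
$$a(s,y)=\big(\phi_{S_0}(y),\ 0,\ \beta\omega_s,\ \sqrt\theta\big).$$
The points $p(i,s,y)$ are the light points, and have price $\rho$. The points $a(s,y)$ are the *anchors*, and have weight $Wt$ and price $\rho/W$.

There are $N=tq|\mathcal Y|$ light points, and the total weight is $(W+1)N$. All norms are $O(1)$, and the dimension is $O(g)$. By (A1), evaluation on $\mathcal P$ is injective on $\mathcal Y$, so $\log|\mathcal Y|=O(g)$.

We organize the light points in three ways.

**Layers.** Layer $i$ consists of the points $p(i,s,y)$ with $i$ fixed. Consider two of them. If they have the same $s$, then (A1) shows that their squared distance is at least $2\cdot1.17=2\rho$. Otherwise (A1) shows that it is at least $2(1+\zeta+\beta^2)=2\rho$. So (9) applies to each layer.

**Groups.** The group of the anchor $a=a(s,y)$ is $\{p(i,s,y):i\le t\}$. The function $f_0$ is nonzero exactly on $S_0$. So the vectors $v_i=p(i,s,y)-a$ satisfy
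$$\langle v_i,v_{i'}\rangle=H_{ii'}+\kappa\langle z_i,z_{i'}\rangle+\theta=\rho\,1[i=i']+\theta .$$
Let $E$ be any set of $j\ge0$ points of the group. Using $\rho=\theta Wt$,
$$\min_c\Big(Wt\|a-c\|^2+\sum_{p\in E}\|p-c\|^2\Big)=j(\rho+\theta)-\frac{j\rho+j^2\theta}{Wt+j}=j\rho. \tag{11}$$
The minimizer $c$ has $\|c-a\|^2=j\theta/(Wt+j)\le\rho/W^2$. Therefore
$$\big|\,\|p-c\|^2-\rho\,\big|\le4/W\qquad\text{for all }p\in E. \tag{12}$$

Groups are well separated. If $y\ne y'$, then by (A1) they differ at no fewer than $0.17m$ places outside $S_0$, which adds at least $0.34$ to the squared distance. If $s\ne s'$, the third component adds $2\beta^2>0.18$. Hence, whenever $(s',y')\ne(s,y)$,
$$\|a(s',y')-a(s,y)\|^2\ge0.18,\qquad\|p(i,s',y')-a(s,y)\|^2\ge\rho+0.18. \tag{13}$$

**Lines.** For $b\in\mathcal Y$ and $f\in A$, let
$$\ell(b,f)=\big\{p\big(i,s,\,b+(x_i+s)(f-f_0)\big):\ i\le t,\ s\in\mathbb F_q\big\}.$$
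This is well defined by (A2), and it has $r=qt$ points. For fixed $f$, the lines partition the light points. So every light point lies on exactly $M$ lines.

Suppose $\ell(b,f)$ and $\ell(b',f')$ share two points. Then $b-b'=x(f'-f)$ for two different functions $x$ of the form $x_i+s$. This forces $f=f'$ and $b=b'$. Hence the lines form a linear hypergraph, and it satisfies the hypotheses of Lemma 7 as $g\to\infty$.

The first component of a point of $\ell(b,f)$ is $\phi(b+(x_i+s)f)$. The support $S$ of $f$ avoids $U$, so it occupies exactly $m$ entries of $I$. Let $c(b,f)=(\phi_S(b),0,0,0)$. Then
$$\|p-c(b,f)\|^2=\kappa(1+\zeta+\beta^2)=\rho-\rho/q\qquad\text{for all }p\in\ell(b,f). \tag{14}$$

### 5.4 Proof of Proposition 6

**Condition (G1).** Fix $c$, and call a point *active* if its term in (G1) is positive. If no anchor is active, apply (9) to each of the $t$ layers. The sum is at most $t\rho=\lambda$.

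Suppose instead that an anchor $a$ is active. Then $\|c-a\|<\sqrt{\rho/W}<0.01$. By (13), the other active points form a subset $E$ of the group of $a$. The sum in (G1) equals
$$\lambda-Wt\|a-c\|^2+\sum_{p\in E}(\rho-\|p-c\|^2),$$
which is at most $\lambda$ by (11).

**Condition (G2).** Let $K_1=\lceil|\mathcal Y|/40\rceil$ and $K=K_1+q|\mathcal Y|$. By Lemma 7, for large $g$, with probability at least $3/4$ over $\sigma$ there are $K_1$ disjoint lines all of whose points have sign $+1$. Choose such lines when they exist. Otherwise choose any $K_1$ lines with a common $f$.

Define $\pi_\sigma$ as follows. Send each chosen line $\ell(b,f)$ to $c(b,f)$. Send each anchor, together with the uncovered points of its group, to the minimizer in (11). This map takes at most $K$ values. By (11) and (14), its cost is
$$\rho N-K_1r\rho/q=\rho N-K_1\lambda=\sum_pw_p\alpha_p-\lambda K,$$
where the last step uses that each anchor has $w_p\alpha_p=\lambda$.

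The chosen lines cover $K_1r\ge N/40$ points. The expected sum of their signs is at least $(\frac34-\frac14)K_1r\ge N/80$. By (12), (14) and $\mathbb E\sum_p\sigma_p=0$,
$$\mathbb E\sum_{p\text{ light}}\sigma_p\|p-\pi_\sigma(p)\|^2\le-\frac\rho q\cdot\frac N{80}+\frac{4N}W\le-\frac N{160q}.$$

Finally, $K\le2q|\mathcal Y|$. So $\log K=O(g)$ and $N/K\ge t/2\gtrsim g$. ∎

## 6. Proof of Theorem 1

**Upper bound.** Suppose first that $n<k\Lambda$. Output a $4k^{-1/d}$-net with at most $k$ points, or the origin if $d=\infty$. Its distortion is at most $16k^{-2/d}$.

Now let $n\ge k\Lambda$. If $d\ge\log_2k$, then $k^{-2/d}\ge1/4$, and Proposition 2 gives the bound. If $d<\log_2k$, Proposition 3 gives it. When $d\ge3$, the rule in both cases is an arbitrary empirical minimizer.

**Lower bound.** If $\Lambda$ is below a sufficiently large universal constant, apply Lemma 5 to the three-point gadget.

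Otherwise, let $g$ be the largest power of $2^{50}$ with $C_1g\le\Lambda$. The gadget of Proposition 6 then has dimension at most $d$, and it satisfies $K\le k$ and $N/K\gtrsim\Lambda$. Lemma 5 gives
$$J(n,k,d)\gtrsim k^{-2/d}\min\Big\{1,\sqrt{k\Lambda/n}\Big\}.\qquad∎$$
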